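\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\td}{\tilde}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
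\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\ext}{\mathrm{ext}}

\begin{document}

\title[Almost Lipschitz entropy solutions]{Non-uniqueness of almost Lipschitz entropy solutions to the isentropic compressible Euler equations with prescribed initial density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the isentropic compressible Euler equations with any smooth pressure law satisfying $p'>0$, we construct a continuum of entropy solutions which share their initial data, satisfy the energy equation, and are $\beta$-H\"older continuous for every $\beta<1$. This range is optimal; Giri and Kwon obtained $\beta<1/7$. The initial density is prescribed. It can be any smooth positive function on $\T^2$, and any smooth positive function on $\T^3$ which is axisymmetric near one circle. In both dimensions, data with this kind of non-uniqueness approximate every smooth datum in $C^\beta$.
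\end{abstract}

\maketitle

\section{Introduction}

We study an isentropic gas on $[0,T]\times\T^d$, $d\in\{2,3\}$. Its density $\varrho>0$ and momentum $m=\varrho u$ obey
\begin{equation}\label{CE}
\pa_t\varrho+\div m=0,\qquad \pa_t m+\div\Big(\frac{m\otimes m}{\varrho}\Big)+\na p(\varrho)=0 .
\end{equation}
Let $P$ solve $\varrho P'=P+p$. A bounded weak solution is an \emph{entropy solution} if
\begin{equation}\label{LEI}
\pa_t\Big(\frac{|m|^2}{2\varrho}+P(\varrho)\Big)+\div\Big(\frac m\varrho\Big(\frac{|m|^2}{2\varrho}+P(\varrho)+p(\varrho)\Big)\Big)\le 0
\end{equation}
in distributions. The case of equality is the \emph{energy equation}.

When $p'>0$, a Lipschitz solution is the only entropy solution with its initial data \cite{Daf}. Bounded entropy solutions are not unique \cite{DLS,Ch,CDK}, even for an $L^r$-dense set of data \cite{BM}. Giri and Kwon \cite{GK} showed that continuity does not restore uniqueness. For every smooth positive density on $\T^3$ and every $\beta<1/7$, they found infinitely many $C^\beta$ solutions which satisfy the energy equation and have the same initial data. Mao and Qu \cite{MQ} reached every $\beta<1/3$, but without \eqref{LEI}. These works use convex integration. Above the exponent $1/3$ the energy equation is automatic \cite{FGSW}.

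We show that non-uniqueness with a prescribed smooth initial density persists up to the Lipschitz threshold. Call a function on $\T^3$ \emph{axisymmetric near a circle} if, in a neighbourhood of some Euclidean circle, it is invariant under the rotations about the axis of that circle. This holds, for instance, if the function is constant on some ball, however small.

\begin{thm}\label{thm}
Let $d\in\{2,3\}$, let $\varrho_0\in C^\infty(\T^d)$ be positive, and let $p$ be smooth with $p'>0$ on the range of $\varrho_0$. If $d=3$, assume that $\varrho_0$ is axisymmetric near a circle. Then there are $T>0$, a momentum $m_0$, and a continuum of distinct solutions of \eqref{CE} with initial data $(\varrho_0,m_0)$ which stay away from vacuum, satisfy the energy equation, and have
\begin{equation}\label{reg}
\varrho\in C^{1,\beta}([0,T]\times\T^d),\qquad m\in C^{\beta}([0,T]\times\T^d)\qquad\text{for every }\beta<1 .
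\end{equation}
\end{thm}

In two dimensions, such solutions accompany any smooth solution for as long as it exists.

\begin{thm}\label{thm2}
Let $(\hat\varrho,\hat m)$ be a smooth solution of \eqref{CE} on $[0,T]\times\T^2$ with $\hat\varrho>0$ and $p'(\hat\varrho)>0$. Let $\mathcal O$ be a non-empty open set, $\beta_0<1$ and $\varepsilon>0$. There is $m_0$, equal to $\hat m(0)$ outside $\mathcal O$, such that $(\hat\varrho(0),m_0)$ is the initial datum of a continuum of solutions on $[0,T]$ which satisfy \eqref{reg} and the energy equation. All of them are $\varepsilon$-close to $(\hat\varrho,\hat m)$ in $C^{\beta_0}([0,T]\times\T^2)$.
\end{thm}

Adding a dummy variable gives the same statement for solutions on $\T^3$ which do not depend on $x_3$ and have $\hat m_3=0$, with $\mathcal O\times\T$ in place of $\mathcal O$. In particular, every $T$ is allowed when $\varrho_0$ is constant.

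\begin{cor}\label{cor}
Let $d\in\{2,3\}$, $p'>0$ and $\beta_0<1$. Every smooth datum on $\T^d$ with positive density is a limit in $C^{\beta_0}$ of data for which the conclusion of Theorem \ref{thm} holds.
\end{cor}

\begin{rem}
By weak-strong uniqueness, $\beta=1$ is impossible. The solutions in \cite{GK} have a common smooth density, and $p$ may even be constant there. Neither feature is compatible with non-uniqueness above the exponent $1/3$; see Lemma \ref{lem:rigid}. In two further respects Theorem \ref{thm} is narrower than the theorem of \cite{GK}: the time $T$ is not arbitrary, and for $d=3$ it needs a local symmetry. The symmetry serves to exclude uncontrolled vortex stretching, and we have not been able to remove it.
\end{rem}

The proof does not use convex integration. We insert into the velocity a sequence of ever smaller and faster unstable vortices. A perturbation of one vortex grows and then triggers the next larger one, and the times needed are summable. Such cascades recently led to non-uniqueness for the unforced \emph{incompressible} Euler equations in the plane; see Hou, Qin, Song and Zhang \cite{HQSZ1,HQSZ2} and Coiculescu \cite{Co}, as well as Choi \cite{Choi} and, for the forced equations, Vishik \cite{Vi}. The closest construction is \cite{HQSZ1}, which uses a stationary array of neutral two-layer vortices with an unstable second angular mode. The cascade mechanism is thus not new. Our vortex is obtained by smoothing a piecewise constant one, following Castro, Faraco, Mengual and Solera \cite{CFMS}. We prove all the properties of it that we need.

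Two difficulties are specific to our problem. First, the vorticity is unbounded and rough, which places it outside local theories such as \cite{Zh}, while a smooth initial density forces each vortex to emit sound at its own length scale. We prove an existence theorem for such data. It combines a normal form correction of the acoustic energy with an arbitrarily small loss of derivatives, in the spirit of \cite{Sh} and \cite{CL}. Second, the initial datum is not stationary. The surrounding flow disturbs each vortex far more than the cascade does, and would trigger it prematurely. We prevent this by tuning one complex parameter per vortex with a degree argument.

\section{Outline of the proof}\label{sec:outline}

\subsection{A weighted planar system}
Fix a smooth positive weight $\fb$ on $\T^2$. Let $h=h(\varrho)$ with $h'=p'/\varrho$, and set $c^2=p'(\varrho)$, $\sigma=\log(\fb\varrho)$ and $D=\pa_t+u\cdot\na$. We consider
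\begin{equation}\label{sys}
Du+\na h=0,\qquad D\sigma+\div u=0 .
\end{equation}
For $\fb=1$ this is \eqref{CE}. Where $\fb$ is the distance to an axis, it describes three-dimensional axisymmetric flows without swirl. The system is symmetrizable hyperbolic, so we may use local well-posedness for smooth data and finite speed of propagation \cite{Ma}. The vorticity $\omega=\curl u$ satisfies
\begin{equation}\label{vort}
\pa_t\omega+\div(u\omega)=0,\qquad D(e^{-\sigma}\omega)=0 .
\end{equation}
We write $\norm{\cdot}_r$ for the spatial $L^r$ norm. For a fixed $J\ge1$ and $\gamma\in[\frac34,1)$, put
\[
[w]_\gamma=\norm{w}_{H^{1+\gamma}}+\norm{\tr(\na w)^2}_{H^\gamma}+\sup_{r\ge2}r^{-J}\norm{\na w}_r .
\]

\begin{prop}[Uniform existence]\label{p:exist}
Let $(\hat h,\hat u)$ be a smooth solution of \eqref{sys} on $[0,T]$ with $c^2>0$. There is $\varepsilon_0>0$ with the following property. If $w_0$ is smooth and divergence-free and $[w_0]_{3/4}\le\varepsilon_0$, then the solution with data $(\hat h(0),\hat u(0)+w_0)$ is smooth on $[0,T]$. Uniformly in time, and for $4\le r<\infty$,
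\begin{equation}\label{unif}
\norm{(h-\hat h,u-\hat u)}_2\le C\norm{w_0}_2,\qquad
\norm{\na_{t,x}u}_r+\norm{\na^2_{t,x}h}_r+\norm{\na\div u}_r\le C_r .
\end{equation}
The constant $C_r$ depends on $w_0$ only through an upper bound for $[w_0]_{1-1/r}$.
\end{prop}

\subsection{The initial data}
Lemma \ref{lem:vortex} provides a vortex $U$ and perturbations $W_\alpha$, $\alpha\in\C$. They are smooth, divergence-free and supported in the unit disc. Let $b=1.01$, let $\Lambda$ be a large absolute constant, and define
\[
L_q=b^q,\qquad \ell_q=e^{-L_q},\qquad M_q=\Lambda^q=L_q^K,\qquad R_q=M_q^{2/3},\qquad d_q=R_q\ell_q,
\]
where $K=\log\Lambda/\log b\ge100$. The $q$th vortex has radius $\ell_q$, vorticity of size $M_q$, and distance $d_q$ from the origin. We also set
\[
\theta_q=\ell_{q+1}/\ell_q=e^{-L_q/100},\qquad t_q=L_q/M_q .
\]
For $\ba=(\alpha_{q_0},\dots,\alpha_n)$ with $|\alpha_q|\le1$, let
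\begin{equation}\label{data}
w_0(x)=\sum_{q=q_0}^nM_q\ell_q\,(U+W_{\alpha_q})\Big(\frac{x-(d_q,0)}{\ell_q}\Big).
\end{equation}
The summands have disjoint supports. With $J=K+1$, the $q$th one contributes at most $C(M_q^2\ell_q^{1-\gamma}+L_q^{-1})$ to $[w_0]_\gamma$. Hence $[w_0]_\gamma\to0$ as $q_0\to\infty$ for each $\gamma<1$, uniformly in $n$ and $\ba$. For large $q_0$, Proposition \ref{p:exist} therefore gives smooth solutions $(h[\ba],u[\ba])$ on $[0,T]$. They depend continuously on $\ba$ and satisfy \eqref{unif} uniformly.

\begin{prop}[Bifurcation]\label{p:bif}
Suppose that $\hat u(0)$ is irrotational near the origin, and let $q_0$ be large. There is $\kappa_0>0$ such that for every $n\ge q_0$ there are parameters $\ba^*$ and $\ba$, differing only in their last entry, with
\[
\norm{u[\ba]-u[\ba^*]}_{C^0([0,T]\times\T^2)}\ge\kappa_0 .
\]
\end{prop}

\subsection{Proof of Theorem \ref{thm2}}
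We argue for \eqref{sys} with any weight, and assume $0\in\mathcal O$. Take a smooth $\psi$ with $\Delta\psi=\curl\hat u(0)$ near $0$, $\psi(0)=0$ and $\na\psi(0)=0$. Take a cutoff $\chi$ equal to $1$ near $0$. The fields $w_0=-\na^\perp(\chi(x/\rho)\psi)$ satisfy $[w_0]_\gamma\to0$ as $\rho\to0$, for every $\gamma<1$. By Proposition \ref{p:exist} and interpolation, the corresponding smooth solutions converge to $(\hat h,\hat u)$ in $C^{\beta_0}$. So we may assume that $\hat u(0)$ is irrotational near $0$.

Fix a large $q_0$, and let $\ba^{*,n}$ and $\ba^n$ be given by Proposition \ref{p:bif}. Along a subsequence, every entry of $\ba^{*,n}$ converges. By \eqref{unif}, we may also assume that $u[\ba^{*,n}]$ converges uniformly to some $u^\infty$.

Let $\kappa\in[0,\kappa_0]$. By the intermediate value theorem, the segment from $\ba^{*,n}$ to $\ba^n$ contains a point $\ba^{\kappa,n}$ with
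\[
\norm{u[\ba^{\kappa,n}]-u[\ba^{*,n}]}_{C^0([0,T]\times\T^2)}=\kappa .
\]
Along a further subsequence these solutions converge uniformly to a solution $(h^\kappa,u^\kappa)$. Since $M_n\ell_n\to0$, its initial datum is $(\hat h(0),u^\infty(0))$ for every $\kappa$. Since $\norm{u^\kappa-u^\infty}_{C^0}=\kappa$, the solutions are distinct.

The regularity \eqref{reg} follows from \eqref{unif}, and so does the closeness to $(\hat h,\hat u)$ when $q_0$ is large. The energy equation holds because the solutions are uniform limits of smooth solutions. \qed

\subsection{Proof of Theorem \ref{thm} and Corollary \ref{cor}}
For $d=2$, apply Theorem \ref{thm2} to a local smooth solution.

Let $d=3$. Let $\hat u_0$ be any smooth velocity which vanishes near the circle, and let $\hat V_3$ be the local smooth solution with data $(\varrho_0,\hat u_0)$. In a meridional plane, take a small disc $B_{4\rho}$ centred on the circle, such that $\varrho_0$ is axisymmetric and $\hat u_0=0$ on the solid torus which it generates. Regard $B_{4\rho}$ as a subset of $\T^2$. Extend the density, without enlarging its range, and the distance to the axis from $B_{3\rho}$ to smooth positive functions on $\T^2$. With the second function as the weight $\fb$, let $\hat V_2$ be the local smooth solution of \eqref{sys} with this density and zero initial velocity.

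Apply the previous proof to $\hat V_2$ with $\mathcal O=B_{\rho/2}$. By finite speed of propagation, the following holds if $T$ is small. The solution $\hat V_3$ coincides with the rotation of $\hat V_2$ on the solid torus generated by $B_{2\rho}$. All the planar solutions constructed above coincide with $\hat V_2$ outside $B_\rho$. We may therefore rotate them about the axis and continue them by $\hat V_3$. The results are distinct, have the same initial data, and are uniform limits of smooth solutions of \eqref{CE}. This proves Theorem \ref{thm}, with $m_0$ as close to $\varrho_0\hat u_0$ in $C^{\beta_0}$ as we wish.

Any smooth datum can be approximated in $C^{\beta_0}$ by smooth data which are constant on a small ball. After a Galilean transformation the velocity vanishes on that ball. Corollary \ref{cor} follows. \qed

\section{Estimates on the acoustic part}\label{sec:acoustic}

In this section we prove Proposition \ref{p:exist}. Write
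\[
A=\na u=(\pa_ju_i)_{ij},\qquad \vartheta=\div u,\qquad N=\na^2\Delta^{-1},\qquad \QQ=\na\Delta^{-1}\div,\qquad \PP=I-\QQ .
\]
We shall estimate the pair
\[
f=(\phi,Y),\qquad \phi=-D\vartheta=\Delta h+\tr A^2,\qquad Y=\QQ(D\na h)=\na Dh-\QQ(A^\top\na h).
\]
It belongs to the space $\mathcal G$ of pairs in $L^2$ whose second component is a gradient.

\subsection{Bootstrap assumptions}
Let $\mathsf z=(h,u,\na h,Dh)$, and let $\hat{\mathsf z}$ be the same quantity for $(\hat h,\hat u)$. We work on a time interval on which the solution is smooth and
\begin{equation}\label{boot}
\norm{\mathsf z-\hat{\mathsf z}}_\infty\le\delta_0,\qquad \norm{f}_4\le C_* .
\end{equation}
Here $\delta_0$ is so small that $\varrho$ and $c^2$ stay in compact subsets of $(0,\infty)$, and $C_*$ will be chosen at the end.

The first bound makes $\vartheta$ bounded. Calder\'on--Zygmund operators have norm $O(r)$ on $L^r$ for $r\ge2$. Hence \eqref{vort} gives
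\begin{equation}\label{Ar}
\norm{A}_r\le Cr^{J+1}\qquad(r\ge2).
\end{equation}
The $L^2$ estimate for the difference with $(\hat h,\hat u)$ gives the first inequality in \eqref{unif}. The constants in these two estimates do not depend on $C_*$.

Smoothness cannot be lost while \eqref{boot} holds. Indeed, $\norm{\omega}_\infty\le C\norm{\omega(0)}_\infty$, and we have the standard estimates
\[
\tfrac{d}{dt}\norm{(h,u)}_{H^3}\le C(1+\norm A_\infty)(1+\norm{(h,u)}_{H^3}),\qquad
\norm A_\infty\le C(1+\norm\omega_\infty)\log(e+\norm u_{H^3}).
\]

From now on, constants may depend on $C_*$. Let $\Gamma$ denote any smooth function of $(x,\mathsf z)$, and let $X=\PP(A^\top\na h)$. From \eqref{sys} we get $Dh=-c^2(\vartheta+u\cdot\na\log\fb)$, and then
\begin{equation}\label{rel}
\begin{gathered}
\na^2h=N(\phi-\tr A^2),\qquad \na Dh=Y+\QQ(A^\top\na h),\qquad D\na h=Y-X,\\
D^2h=c^2\phi+\Gamma,\qquad DA=-\na^2h-A^2 .
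\end{gathered}
\end{equation}
Thus $\na\Gamma$, $D\Gamma$ and $DA$ are bounded in $L^4$. We also need the commutator estimate
\begin{equation}\label{comm}
\norm{[D,N]\psi}_r\le C_r\norm{\,|A|\,|N\psi|\,}_r,\qquad 1<r<\infty .
\end{equation}
To see it, put $Z=\na\Delta^{-1}\psi$. Then $D\na Z=\na DZ-(\na Z)A$. Up to a constant, both $\div DZ-D\psi$ and $\curl DZ$ are $O(|A||\na Z|)$, and \eqref{comm} follows. The entries of $\QQ$ are those of $N$, so $[D,\QQ]$ is estimated in the same way.

\subsection{The equation for $f$}
For $g=(\phi,Y)\in\mathcal G$ and $k\in\{2,3\}$, define
\[
\cD g=(D\phi,\QQ DY),\qquad
\cB_kg=\big(\div Y-(k+1)A:N\phi,\ \na(c^2\phi)-k\,\QQ(A^\top Y)\big).
\]
For the components of $f$, the relations \eqref{rel} give
\[
D\phi=\div Y-3A:\na^2h-2\tr A^3 .
\]
Commuting $D$ and $\na$ twice, and using $\div X=0$, we also find
\[
D^2\na h=\na\big(D^2h+\tfrac12|\na h|^2\big)-2A^\top D\na h,\qquad \QQ DX=\QQ(AX-\vartheta X).
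\]
Hence
\[
\QQ DY=\na(c^2\phi)-2\QQ(A^\top Y)+\na\Gamma+\QQ\big((2A^\top+A-\vartheta I)X\big).
\]
Expanding $\na\Gamma$ and $\na^2h$ by \eqref{rel}, we arrive at
\begin{equation}\label{feq}
\cD f=\cB_2f+\cR f+F .
\end{equation}
Here $\cR(\phi,Y)=(0,\QQ(\Gamma_1N\phi+\Gamma_2Y))$ is bounded on $L^2$ and on $H^1$. The source $F\in\mathcal G$ is built from $A$ and functions $\Gamma$ by means of products, $N$ and $\QQ$. By \eqref{Ar} and \eqref{comm},
\[
\norm F_4+\norm{\cD F}_2\le C .
\]

The zero-order terms of $\cB_2$, and those of its $L^2$ adjoint $\cB_2^*$, are bounded from $L^4$ to $L^2$. The principal parts are elliptic on $\mathcal G$, so
\begin{equation}\label{ell}
\norm{g}_{H^1}\simeq\norm{\cB_2g}_2+\norm g_2\simeq\norm{\cB_2^*g}_2+\norm g_2 .
\end{equation}

\subsection{Two linear estimates}
The energy identity for $\cD-\cB_k$ contains the unbounded coefficient $A$. We remove its high frequencies by a normal form. Let $r$ be large, let $\mu=r^{2J+2}$, let $u_\mu$ be the spatial mollification of $u$ at scale $\mu^{-1}$, and let $v=u-u_\mu$. By \eqref{Ar}, $u$ is bounded in every $C^\beta$ with $\beta<1$. Therefore
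\begin{equation}\label{vbd}
\norm{\na u_\mu}_\infty\le C\sqrt r,\qquad \norm v_\infty\le Cr^{-J-1},\qquad \norm{\div v}_\infty+\norm{Dv}_\infty\le C .
\end{equation}
For the last bound, note that $Du=-\na h$ is bounded. Moreover, an integration by parts bounds $u\cdot\na u_\mu-(u\cdot\na u)_\mu$ by $C\norm{u}_{C^{1/2}}^2+C\norm{\vartheta}_\infty\norm u_\infty$.

For $g=(\phi,Y)\in\mathcal G$, define
\[
E_k(g)=\int c^2\phi^2+|Y|^2-2k\,\phi\,v\cdot Y-2(k+1)\,v\cdot(N\phi)Y\,dx=\langle\mathcal S_kg,g\rangle .
\]
For large $r$, the symmetric operator $\mathcal S_k$ is a small perturbation of $\operatorname{diag}(c^2,1)$ on both $L^2$ and $L^4$.

\begin{lem}\label{lem:energy}
For $k\in\{2,3\}$ and every smooth $g(t)\in\mathcal G$,
\[
\frac d{dt}E_k(g)\le C\sqrt r\,\norm g_2^2+C\norm g_2^{2-4/r}\norm g_4^{4/r}+C\norm g_2\norm{(\cD-\cB_k)g}_2 .
\]
\end{lem}

\begin{proof}
Write $\approx$ for equality up to terms bounded by the right-hand side. Since $\vartheta$ and $Dc^2$ are bounded, \eqref{vbd} gives
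\begin{equation}\label{en0}
\frac12\frac d{dt}\int c^2\phi^2+|Y|^2\approx-k\int Y\cdot(\na v)Y-(k+1)\int c^2\phi\,\na v:N\phi .
\end{equation}
As $Y$ is a gradient, $\PP DY=-\PP(A^\top Y)$ and $N\div Y=\na Y$. Together with \eqref{comm}, this yields
\[
D\phi=\div Y+\rho_1,\qquad DY=\na(c^2\phi)+\rho_2,\qquad DN\phi=\na Y+\rho_3,
\]
where, by H\"older's inequality,
\[
\norm{\rho_i}_2\le C\norm A_r\norm g_2^{1-4/r}\norm g_4^{4/r}+C\norm{(\cD-\cB_k)g}_2 .
\]
Since $\norm v_\infty\norm A_r\le C$, we may discard $\rho_i$ whenever it is multiplied by $v$. Since $\div v$ and $\na c^2$ are bounded,
\[
\int\phi\,v\cdot\na(c^2\phi)\approx0,\qquad \int c^2\phi\,v\cdot\na\phi\approx0,\qquad \int v\cdot(\na Y)Y=\frac12\int v\cdot\na|Y|^2\approx0 .
\]
Using also $\div N\phi=\na\phi$ and the bound on $Dv$, we obtain
\begin{align*}
\frac d{dt}\int\phi\,v\cdot Y&\approx\int(v\cdot Y)\div Y\approx-\int Y\cdot(\na v)Y,\\
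\frac d{dt}\int v\cdot(N\phi)Y&\approx\int v\cdot(N\phi)\na(c^2\phi)\approx-\int c^2\phi\,\na v:N\phi .
\end{align*}
These terms cancel the right-hand side of \eqref{en0}.
\end{proof}

\begin{lem}\label{lem:diff}
Let $g(t)\in\mathcal G$ be smooth and let $g'=\cB_2g+F$. At any time at which $\cD g=g'+\cR g$,
\[
\norm{(\cD-\cB_3)g'}_2\le C(1+\norm g_{H^1}).
\]
\end{lem}

\begin{proof}
Write $g=(\phi,Y)$. We compute modulo terms of $L^2$ norm at most $C(1+\norm g_{H^1})$. These include $\cD F$, $\cB_2\cR g$ and $\na(\phi Dc^2)$. They also include every term in which an undifferentiated $g$ meets $DA$ or two factors $A$. Now
\[
D\div Y=\div DY-A:N\div Y,\qquad D\na(c^2\phi)=\na D(c^2\phi)-A^\top\na(c^2\phi).
\]
With \eqref{comm} we get, modulo such terms,
\[
[\cD,\cB_2]g=\big(-A:N\div Y,\ -\QQ(A^\top\na(c^2\phi))\big)=(\cB_3-\cB_2)g' .
\]
Hence $\cD g'=\cB_2g'+(\cB_3-\cB_2)g'$ modulo such terms.
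\end{proof}

\subsection{Proof of Proposition \ref{p:exist}}
Let $\kappa$ be large and let $r=\log\kappa$. Define
\[
\cE_\kappa(t)=\kappa^{-2}+\min_{g\in\mathcal G\cap H^1}\Big\{E_2(f-g)+\kappa^{-2}\big(E_3(\cB_2g+F)+\norm g_2^2\big)\Big\}.
\]
This is a continuous function of $t$. By \eqref{ell},
\begin{equation}\label{Kf}
\cE_\kappa\simeq\kappa^{-2}+\inf_g\big(\norm{f-g}_2^2+\kappa^{-2}\norm g_{H^1}^2\big).
\end{equation}

Let $g$ be the minimizer at a time $t_0$, and let $g'=\cB_2g+F$. It solves the elliptic equation
\[
\cB_2^*\mathcal S_3g'=\kappa^2\mathcal S_2(f-g)-g,
\]
so it is smooth. By \eqref{ell}, \eqref{boot} and $\cE_\kappa\ge\kappa^{-2}$,
\[
\norm{g'}_4\le C\norm{\mathcal S_3g'}_{H^1}\le C\kappa^2\cE_\kappa^{1/2},\qquad \norm{f-g}_4\le C\kappa\,\cE_\kappa^{1/2}.
\]
Extend $g$ affinely in time so that $\cD g=g'+\cR g$ at $t_0$, and use it as a competitor for $t>t_0$. By \eqref{feq}, $(\cD-\cB_2)(f-g)=\cR(f-g)$ at $t_0$. Apply Lemma \ref{lem:energy} to $f-g$ with $k=2$, and to $g'$ with $k=3$, using Lemma \ref{lem:diff}. Since $\kappa^{4/r}=e^4$, the upper right derivative of $\cE_\kappa$ at $t_0$ is at most $C\sqrt{\log\kappa}\,\cE_\kappa$.

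The norm $\norm{f(0)}_{H^\gamma}$ is controlled by $[w_0]_\gamma$, so $\cE_\kappa(0)\le C\kappa^{-2\gamma}$. Hence
\[
\cE_\kappa(t)\le C\kappa^{-2\gamma}e^{C\sqrt{\log\kappa}} .
\]
By \eqref{Kf}, $f$ is bounded in $H^{\gamma'}$ for every $\gamma'<\gamma$.

It remains to improve \eqref{boot}. Fix $C_*$ and let $\varepsilon_0\to0$. Then $(h,u)\to(\hat h,\hat u)$ in $L^2$, while $\mathsf z$ and $\vartheta$ are bounded in $W^{1,4}$. Thus $\norm{\mathsf z-\hat{\mathsf z}}_\infty\to0$.

By \eqref{Ar}, the field $f-(\Delta h,\na Dh)$ is bounded in $L^4$ independently of $C_*$. Split $f$ into its mollification at scale $\kappa^{-1}$ and a remainder. The bound on $f$ in $H^{2/3}$ gives
\[
\norm f_4\le C_0+C\kappa\norm{\mathsf z-\hat{\mathsf z}}_\infty+C(C_*)\kappa^{-1/6},
\]
where $C_0$ does not depend on $C_*$ and may be taken to exceed $\norm{f(0)}_4$. Choose $C_*=C_0+1$, then $\kappa$ large, and finally $\varepsilon_0$ small. Both inequalities in \eqref{boot} become strict, so they hold on $[0,T]$.

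Finally, take $\gamma=1-1/r$ for a given $r\ge4$. Then $f$ is bounded in $L^r$, and \eqref{unif} follows from \eqref{Ar} and \eqref{rel}. \qed

\section{Construction of the vortex}\label{sec:vortex}

We now work on $\R^2$, with $z=y_1+iy_2=re^{i\varphi}$, and write $B_\rho$ for the disc of radius $\rho$ about the origin. Let $\cK=y^\perp/(2\pi|y|^2)$ be the Biot--Savart kernel, $\mathcal H$ the space of divergence-free fields in $L^2$, and $\PP$ the projection onto it. For $U=\Omega(r)y^\perp$ with $\Theta=\curl U$, the linearized incompressible Euler operator is
\[
\cL v=-\PP\big((\curl v)U^\perp+\Theta v^\perp\big).
\]

\begin{lem}\label{lem:vortex}
There are $U=\Omega(r)y^\perp\in C_c^\infty(B_1)$, a number $\lambda$ with $\Re\lambda=1$, a complex field $\mathbf e$, and a bounded real-linear map $a:\mathcal H\to\C$ with the following properties.
\begin{enumerate}
\item[(i)] For $s\ge0$ we have $a(e^{s\cL}v)=e^{\lambda s}a(v)$ and
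\[
\norm{e^{s\cL}v-2\Re(e^{\lambda s}a(v)\mathbf e)}_2\le C(1+s)^5\norm v_2 .
\]
Rotating $v$ by an angle $\varphi_0$ multiplies $a(v)$ by $e^{-2i\varphi_0}$.
\item[(ii)] $\curl\mathbf e=g(r)e^{2i\varphi}$ is supported in $B_1$, and $\int\bar z^2\curl\mathbf e\ne0$.
\item[(iii)] There is $c_0\ne0$ such that $a(-\PP(\Theta e^\perp))=c_0\,\pa_z^2H(0)$ whenever $e=\na^\perp H$ with $H$ harmonic in $B_1$.
\item[(iv)] There are divergence-free $W_\alpha\in C_c^\infty(B_1)$, real-linear in $\alpha\in\C$, with $a(W_\alpha)=\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
The radius of the supports and $\Re\lambda$ can be normalized at the end by scaling. Let $\rho_\epsilon$ be a standard mollifier, and let $\Theta$ be the compactly supported solution of
\[
-r^2\Theta'(r)=2\rho_\epsilon(r-1)-2\rho_\epsilon(r-\sqrt3).
\]
Then $\int\Theta\,r\,dr=0$, so $U$ has compact support. As $\epsilon\to0$, $\Omega$ tends to $2/3$ on the inner layer and to $0$ on the outer layer.

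Let $\mathcal X\subset\mathcal H$ consist of the fields with vorticity $-\Theta'\xi/r$, where $\xi\in L^2(|\Theta'|\,dr\,d\varphi)$ has zero angular mean. We give it the norm of $\xi$. It is invariant under $e^{s\cL}$. On the mode $e^{ik\varphi}$ with $k\ge1$, the evolution is $\pa_s\xi=-ikT_k\xi$, where
\[
T_k\xi=\Omega\xi+\psi,\qquad \psi(r)=\frac1{2k}\int\min\Big(\frac r{r'},\frac{r'}r\Big)^k\xi(r')\Theta'(r')\,dr' .
\]
Here $\psi$ is the stream function. The operator $T_k$ is symmetric for the form $[\xi,\xi']=-\int\xi\overline{\xi'}\,\Theta'\,dr$.

Rescale each layer to unit width. As $\epsilon\to0$, $T_k$ converges in norm. On functions with zero mean on each layer, the limit acts as $2/3$ on the inner layer and as $0$ on the outer one. On functions with constant values $(\xi_1,\xi_2)$ on the two layers, it acts by the matrix
\[
\begin{pmatrix}\frac23-\frac1k&\frac1{3k}3^{-k/2}\\[2pt] -\frac1k3^{-k/2}&\frac1{3k}\end{pmatrix},
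\]
and there $[\xi,\xi]=2|\xi_1|^2-\frac23|\xi_2|^2$.

\emph{Modes $k\ge3$.} The conserved form $[(T_k-\frac29)\xi,\xi]$ is positive definite in the limit. Indeed, on constants its diagonal entries are at least $\frac29$ and $\frac2{27}$, and its off-diagonal entry is at most $\frac29 3^{-3/2}$. Since $\norm{T_k-\Omega}\le C/k$, the form is positive definite uniformly in $k\ge3$ once $\epsilon$ is small. So these modes stay uniformly bounded.

\emph{Mode $k=2$.} The matrix has the eigenvalues $\frac16\pm\frac{i}{6\sqrt3}$. For small $\epsilon$, the spectrum of $T_2$ consists of two nearby simple eigenvalues and two clusters near $2/3$ and $0$. On the spectral subspace of each cluster the conserved form $[\xi,\xi]$ is definite, so the evolution there is bounded. One of the two eigenvalues gives $\lambda$ and $\mathbf e$, and the other gives a decaying mode.

\emph{Mode $k=1$.} Let $(T_1-\tau)\xi=\xi_0$, where $\tau$ is non-real and lies in a bounded set. The function $\Psi=\psi/r$ satisfies $(r^3\Psi')'=-r\Theta'\xi$, and $(r^3\Omega')'=r^2\Theta'$. Therefore
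\[
\Big(r^3(\Omega-\tau)^2\Big(\frac{\Psi}{\Omega-\tau}\Big)'\Big)'=-r\Theta'\xi_0 .
\]
Integrate first from $0$ and then from $\infty$. This gives $|\Psi|\le C|\Im\tau|^{-2}\norm{\xi_0}$, and hence $\norm\xi\le C|\Im\tau|^{-3}\norm{\xi_0}$. Since $T_1-\Omega$ is compact, this is a resolvent bound. A contour at distance $(1+s)^{-1}$ from the real axis yields $\norm{e^{-isT_1}}\le C(1+s)^3$.

We have proved (i) on $\mathcal X$, with the exponent $3$ in place of $5$. Next write $\cL=\cL_0+\cL_1$, where $\cL_1v=-\PP(\Theta v^\perp)$. The operator $\cL_1$ is bounded from $\mathcal H$ to $\mathcal X$, with $\xi=y\cdot v$. If $\Phi_s$ is the flow of $U$, then $e^{s\cL_0}v=\PP\big((\na\Phi_{-s})^\top v\circ\Phi_{-s}\big)$, and this operator has norm at most $C(1+s)$. We have
\[
e^{s\cL}v=e^{s\cL_0}v+\int_0^se^{(s-s')\cL}\cL_1e^{s'\cL_0}v\,ds' .
\]
So (i) holds on $\mathcal H$, with $a(v)=\int_0^\infty e^{-\lambda s}a(\cL_1e^{s\cL_0}v)\,ds$.

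The limit matrix for $k=2$ is real and has non-real eigenvalues. Hence no eigenvector is a multiple of a real vector. In the limit, the moment in (ii) is a non-zero multiple of $\xi_1-\xi_2$, so it does not vanish. In (iii), the mode $k=2$ of $-\PP(\Theta e^\perp)$ has $\xi=-i\pa_z^2H(0)r^2$. The function $r^2$ tends to the real vector $(1,3)$, which has a non-zero component along both eigenvectors. Thus (ii) and (iii) hold for small $\epsilon$.

By density, $a$ does not vanish on some smooth compactly supported divergence-free field. Linear combinations of this field and its rotation by $\pi/4$ give (iv).
\end{proof}

If $\pa_sv=\cL v+G$, then (i) and Duhamel's formula give, for $a=a(v(s))$,
\begin{equation}\label{duh}
\frac{da}{ds}=\lambda a+a(G),\qquad
\norm{v(s)}_2\le C|a|+C(1+s)^5\norm{v(0)}_2+C\int_0^s(1+s-s')^5\norm{G}_2\,ds' .
\end{equation}
If $v=\cK*\zeta$, where $\zeta$ has zero mean and is supported in $B_2$, we shall use
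\begin{equation}\label{interp}
\norm v_2+\norm v_\infty\le C\norm\zeta_\infty,\qquad \norm v_\infty\le C\norm v_2^{1/2}\norm\zeta_\infty^{1/2},\qquad
\norm{\na v}_\infty\le C\norm\zeta_\infty^{1/2}\norm\zeta_{C^1}^{1/2}.
\end{equation}

We next follow the instability into the nonlinear regime.

\begin{defn}
An \emph{unstable orbit} is a solution $\omega=\Theta+\zeta$ of the incompressible Euler equations on $\R\times\R^2$ with the following properties. The vorticity is bounded, has zero mean and compact support, and $\zeta\not\equiv0$. For $s$ near $-\infty$,
\[
\supp\zeta\subset\overline{B_2},\qquad \norm\zeta_\infty\le Ce^{3s/4},\qquad \norm{\na\omega}_\infty\le C .
\]
Its \emph{quadrupole moment} is $Q(s)=\int z^2\omega\,dy$.
\end{defn}

\begin{lem}\label{lem:orbit}
For all but countably many $\Lambda>2$, every unstable orbit satisfies
\begin{equation}\label{laplace}
\int_\R e^{-\lambda s/\Lambda}Q(s)\,ds\ne0 .
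\end{equation}
\end{lem}

\begin{proof}
The field $v=\cK*\zeta$ solves $\pa_sv=\cL v+G$ with $G=-\PP(\zeta v^\perp)=O(e^{3s/2})$. By Lemma \ref{lem:vortex}(i), the limit $\alpha=\lim_{s\to-\infty}e^{-\lambda s}a(v(s))$ exists, and
\begin{equation}\label{anc}
v(s)=2\Re(\alpha e^{\lambda s}\mathbf e)+\int_{-\infty}^se^{(s-s')\cL}G\,ds'=2\Re(\alpha e^{\lambda s}\mathbf e)+O(e^{3s/2}).
\end{equation}

We claim that $\alpha$ determines the solution, even if $\zeta\equiv0$ is allowed. Let $v^1$ and $v^2$ have the same $\alpha$, and set
\[
\Pi=\sup_{s\le s_0}e^{-3s/2}\norm{v^1-v^2}_2<\infty .
\]
The function $\zeta^1-\zeta^2$ is transported by $U+v^1$ with source $-(v^1-v^2)\cdot\na\omega^2$. Hence $\norm{\zeta^1-\zeta^2}_2\le C\Pi e^{3s/2}$, and $\norm{G^1-G^2}_2\le C\Pi e^{9s/4}$. Then \eqref{anc} gives $\Pi\le Ce^{3s_0/4}\Pi$, so $\Pi=0$ for very negative $s_0$. Solutions with bounded, compactly supported vorticity are unique \cite{Yu}, and the claim follows.

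In particular $\alpha\ne0$ for an unstable orbit. Therefore any two unstable orbits differ by a rotation and a time shift. These operations multiply the integral in \eqref{laplace} by a non-zero factor, so it suffices to consider one orbit.

By \eqref{anc} and Lemma \ref{lem:vortex}(ii), $Q\not\equiv0$ and $Q=O(e^s)$ as $s\to-\infty$. The velocity is bounded, so $Q=O(s^2)$ as $s\to+\infty$. The two-sided Laplace transform of $Q$ is thus holomorphic and not identically zero on the strip $\{0<\Re\tau<1\}$. It has at most countably many zeros there.
\end{proof}

We take $\Lambda$ large and such that \eqref{laplace} holds. Section \ref{sec:difference} specifies how large.

The last lemma of this section controls vorticity gradients near $U$.

\begin{lem}\label{lem:grad}
There is $\delta_1>0$ with the following property. On $[0,S]$, let $\omega=\Theta+\zeta=e^\sigma\varpi$ be smooth, of zero mean and supported in $B_2$, with $\norm\sigma_{C^1(B_2)}\le1$. Let $\varpi$ be transported by $U+\cK*\zeta+e$. Suppose that $\norm{\varpi(0)-\Theta}_{C^1}\le1$ and
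\[
S\norm{\pa_\varphi\varpi(0)}_\infty+\int_0^S(1+S-s)\epsilon(s)\,ds\le\delta_1,\qquad \epsilon:=\norm\zeta_\infty^{1/2}+\norm e_{C^1(B_2)} .
\]
Then $\norm{\na\varpi}_\infty\le\norm{\na\Theta}_\infty+2$ on $[0,S]$.
\end{lem}

\begin{proof}
As long as the conclusion holds, \eqref{interp} shows that the velocity differs from $U$ by at most $C\epsilon$ in $C^1(B_2)$. The derivative $\pa_\varphi$ commutes with $U\cdot\na$, and
\[
\na\varpi\cdot(\na U)\na\varpi=(\na\Omega\cdot\na\varpi)\,\pa_\varphi\varpi .
\]
Hence, along trajectories,
\[
\Big|\frac d{ds}\pa_\varphi\varpi\Big|\le C\epsilon,\qquad \frac d{ds}|\na\varpi|\le C|\pa_\varphi\varpi|+C\epsilon .
\]
Integrating twice gives $\norm{\na\varpi}_\infty\le\norm{\na\Theta}_\infty+1+C\delta_1$, and we conclude by continuity.
\end{proof}

\section{Construction of the reference solution}\label{sec:reference}

We return to the solutions with data \eqref{data}, under the hypothesis of Proposition \ref{p:bif}. From now on $q_0$ is large. Constants are independent of $q_0$, $n$, $\ba$ and the index of the vortex, and $o(1)$ refers to $q_0\to\infty$. We only consider times $t\le2t_{q_0-1}=o(1)$. Multiplying $\fb$ by a constant, we arrange that $\sigma(0,0)=0$. Then $\sigma=o(1)$ near the vortices.

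\subsection{Decomposition of the velocity}
Let $\hat u(0)$ be irrotational on $B_{4r_0}$. Let $\omega_j$ be the solution of the first equation in \eqref{vort} whose initial value is the curl of the $j$th summand in \eqref{data}. Then $\omega=\sum_j\omega_j$ on $B_{3r_0}$, and each $\omega_j$ is supported in $B_{r_0}$. With $u_j=\cK*\omega_j$, we have
\begin{equation}\label{pieces}
\int\omega_j=0,\qquad |\omega_j|\le CM_j,\qquad |\supp\omega_j|\le C\ell_j^2,\qquad |u_j|\le CM_j\ell_j .
\end{equation}
The field $u_\ext=u-\sum_ju_j$ is curl-free on $B_{3r_0}$ and has divergence $\div u$. By \eqref{unif}, it is bounded in $W^{2,4}(B_{2r_0})$, and so in $C^{1,1/2}$. Define
\[
u^{<j}=u_\ext+\sum_{i<j}u_i,\qquad u^{>j}=\sum_{i>j}u_i,\qquad \omega^{>j}=\sum_{i>j}\omega_i .
\]
The \emph{centre} $x_j(t)$ is the trajectory of $u^{<j}$ with $x_j(0)=(d_j,0)$.

\begin{lem}\label{lem:sep}
For $t\le2t_{j-1}$ the following hold.
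\begin{enumerate}
\item[(a)] $|\na u^{<j}|\le C$ on $B(x_j,d_{j-1}/4)$.
\item[(b)] $\supp\omega_j\subset B\big(x_j,C\ell_j(1+M_jt)\big)$.
\item[(c)] For $i>j$, both $x_i$ and $\supp\omega_i$ lie within $o(1)d_j$ of $x_j-(d_j,0)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $j$. Note that $M_jt\le2\Lambda L_j=o(R_j)$. By (b) and (c) for the indices $i<j$, the ball in (a) has distance at least $d_i/2$ from $\supp\omega_i$. On this ball,
\[
|\na u_i|\le CM_i\ell_i^2d_i^{-2}=CM_i^{-1/3}.
\]
These bounds are summable, which gives (a) with a uniform constant.

Let $x(t)$ be a curve with $|x'-u^{<j}(t,x)|\le\mathsf w$. As long as it stays in the ball, (a) gives
\begin{equation}\label{curve}
\big|x(t)-x_j(t)-(x(0)-x_j(0))\big|\le Ct\big(\mathsf w+|x(0)-x_j(0)|\big).
\end{equation}
By \eqref{pieces}, this applies with $\mathsf w=CM_j\ell_j$ to the particles of the vortices $i\ge j$ and to the curves $x_i$, $i>j$. This proves (b) and (c).
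\end{proof}

By \emph{$j$-units} we mean the variables $s=M_jt$ and $y=(x-x_j(t))/\ell_j$, with velocities divided by $M_j\ell_j$ and vorticities by $M_j$. In these units, write $\omega_j=\Theta+\zeta_j$, $v_j=\cK*\zeta_j$ and $\varpi_j=e^{-\sigma}\omega_j$. Then
\begin{equation}\label{local}
\pa_s\omega_j+\div\big((U+v_j+e_j)\omega_j\big)=0,\qquad e_j=u^{<j}-u^{<j}|_{y=0}+u^{>j}.
\end{equation}
By Lemma \ref{lem:sep},
\begin{equation}\label{ej}
|e_j(s,0)|+|\na e_j(s,y)|\le C/M_j\qquad\text{for }|y|\le R_j/2 .
\end{equation}

\subsection{Choice of the parameters}

\begin{lem}\label{lem:quiet}
For every $n\ge q_0$ there is $\ba^*$, with $|\alpha_j^*|\le M_j^{-9/10}$, whose solution has the following properties. For every $j$, in $j$-units and for $0\le s\le2L_j$,
\[
\supp\omega_j\subset B_2,\qquad \norm{\zeta_j}_\infty\le M_j^{-4/5},\qquad \norm{\na\varpi_j}_\infty\le\norm{\na\Theta}_\infty+2,\qquad \norm{\na v_j}_\infty\le1 .
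\]
\end{lem}

\begin{proof}
Let $\ba$ lie in the polydisc $\{|\alpha_j|\le M_j^{-9/10}\}$, and let $a_j(s)=a(v_j(s))$, so that $a_j(0)=\alpha_j$. Let $S_j$ be the first time at which $|a_j|=M_j^{-9/10}$, or $2L_j$ if that is smaller. We first prove the four assertions on $[0,S_j]$, dropping the index $j$.

Suppose that the first two hold up to some time. By \eqref{local},
\[
\pa_sv=\cL v+G,\qquad G=-\PP\big(\Theta e^\perp+\zeta(v+e)^\perp\big),\qquad \norm G_2\le C/M .
\]
By \eqref{duh}, $\norm v_2\le CL^6M^{-9/10}$. Moreover,
\[
\pa_s\zeta+\div\big((U+v+e)\zeta\big)=-(v+e)\cdot\na\Theta-\Theta\div e .
\]
Together with \eqref{interp}, this gives
\[
\sup\norm\zeta_\infty\le CM^{-9/10}+CL\big(\sup\norm v_2\,\sup\norm\zeta_\infty\big)^{1/2}.
\]
Hence $\norm\zeta_\infty\le CL^8M^{-9/10}=o(M^{-4/5})$, because $K\ge100$. The radial velocity on $B_2$ is $O(M^{-4/5})$, so the support stays in $B_{3/2}$. By continuity the first two assertions hold on $[0,S]$. The other two follow from Lemma \ref{lem:grad} and \eqref{interp}.

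By \eqref{duh}, $\frac d{ds}|a_j|\ge|a_j|-C/M_j>0$ when $|a_j|=M_j^{-9/10}$. So $S_j$ depends continuously on $\ba$, and the map $\ba\mapsto(a_j(S_j))_j$ is continuous on the polydisc. If $|\alpha_j|=M_j^{-9/10}$, then $S_j=0$ and the $j$th component of this map is $\alpha_j$. The linear homotopy to the identity therefore has no zero on the boundary, and the map has degree one. Let $\ba^*$ be one of its zeros. Then $S_j=2L_j$ for all $j$.
\end{proof}

\section{Estimates on the difference}\label{sec:difference}

Let $\ba$ be obtained from $\ba^*$ by adding $\theta_n$ to the last entry. Starred quantities refer to $\ba^*$ and unstarred ones to $\ba$. A tilde denotes the difference, for example $\td u=u-u^*$. From now on, $j$-units are centred at $x_j^*$ for \emph{both} solutions. Thus \eqref{local} holds for $\omega_j$ with $e_j=e_j^*+\td e_j$, where $\td e_j=\td u-\td u_j$.

Fix $q\in[q_0,n]$, and drop the index from $L_q$, $M_q$, $R_q$ and $\theta_q$. We consider $t\le t_q$, that is, $s\le L$ in $q$-units. We write $X\lessapprox Y$ if
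\[
X\le L^Ce^{C'L/\Lambda}\,Y,
\]
where $C'$ depends only on the objects in Lemma \ref{lem:vortex}. This notation is used a fixed number of times. We choose $\Lambda$ so large that in each case the factor is at most $\theta^{-1/100}$ for large $q_0$.

\subsection{The effect of compressibility}

\begin{lem}\label{lem:compr}
For $t\le t_q$ and in $q$-units, $|\td u_\ext|+|\td\sigma|\le\theta^{10}$ on the region corresponding to $B_{2r_0}$.
\end{lem}

\begin{proof}
We use the original variables. Let $\cN^2=\ell_q^4+\int(|\td u|^2+c^{-2}\td h^2)$, so that $\cN(0)\le CM\ell_q^2$. The first derivatives of $h$ and $h^*$ are bounded, and so are $\div u$ and $\div u^*$. Therefore
\[
\frac d{dt}\cN^2\le C\cN^2+2\int|\na u^*||\td u|^2 .
\]
Using the Biot--Savart law of the torus, we split $\na u^*$ into three parts.

The part generated by $\omega_j^*$, $j<q$, is bounded by $C'M/\Lambda$, by Lemma \ref{lem:quiet}.

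The part generated by $\omega_j^*$, $j\ge q$, has $L^{1.01}$ norm at most $CM\ell_q^{1.98}$, by \eqref{pieces}. Interpolating between $L^2$ and $W^{1,r}$, for a large fixed $r$, gives $\norm{\td u}_{202}^2\le C\cN$. So this part contributes at most $CM\ell_q^{1.98}\cN$.

The last part is generated by the bounded functions $\div u^*$ and $\omega^*-\sum_j\omega_j^*$. Its $L^r$ norm is at most $Cr$. Taking $r=L$, we see that it contributes at most $CL\cN^{2-2/L}\le CL\cN^2$.

Since $Lt_q=o(1)$, Gr\"onwall's inequality gives $\cN\lessapprox\ell_q^{1.98}$.

If $\chi\in C_c^\infty(B_{2r_0})$ equals $1$ on $B_{r_0}$, then $\sum_j\td u_j=\cK*(\chi\curl\td u)$. Hence $\norm{\td u_\ext}_{L^2(B_{2r_0})}\le C\cN$. Both $\td u_\ext$ and $\td\sigma$ are bounded in $W^{2,4}$. By interpolation they are $O(\cN^{3/5})=O(\ell_q^{1.18})$ in the supremum norm. It remains to recall that $\ell_q=\theta^{100}$.
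\end{proof}

\subsection{The field of the other vortices}
In $q$-units, put $\td v=\td u_q$, $\td e=\td e_q$, and
\[
\td a=a(\td v),\qquad \fm=\norm{\td\omega_q}_\infty,\qquad \eta=\norm{\td e}_{L^\infty(B_2)}+\theta^{10}.
\]
By \eqref{pieces}, we always have $\fm\le C$. If $q<n$, define in $(q+1)$-units
\[
\td Q=\int z^2\td\omega_{q+1}\,dy,\qquad \cM=\int|y|^2|\td\omega_{q+1}|\,dy .
\]
The time $s$ in $q$-units is the time $\Lambda s$ in $(q+1)$-units. Set $\cM^\sharp(s)=\cM(\Lambda s)+\int_0^s\cM(\Lambda s')\,ds'$.

\begin{lem}\label{lem:env}
Let $S\le L$, and suppose that $\fm\le\bar\fm$ on $[0,S]$, where $\theta^3\le\bar\fm\le C$. Then on $[0,S]$:
\begin{enumerate}
\item[(i)] $\eta\lessapprox\theta^3+\theta^{2/b}\bar\fm$.
\item[(ii)] If $q<n$ and $\bar\fm\le C\theta^{5/2}$, then $|\td u^{<q+1}|\le C\theta^{5/2}$, and for a fixed $c_1\ne0$,
\begin{align}
\eta(s)&\le C\theta^4R^{-3}\cM^\sharp(s)+C\theta^{4.4},\label{eta}\\
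a(-\PP(\Theta\td e^\perp))&=c_1\theta^4R^{-4}\big(\td Q(\Lambda s)+o(1)\cM^\sharp(s)\big)+O(\theta^{4.4}).\label{signal}
\end{align}
\end{enumerate}
\end{lem}

\begin{proof}
All quantities, including $\ell_j$ and $M_j$, are taken in $q$-units. We have
\[
\td e=\td u_\ext+\sum_{j<q}\td u_j+\td u^{>q}.
\]

\emph{The larger vortices.} Let $\mathsf y=\sum_{j<q}\ell_j\norm{\td\omega_j}_\infty$. By the bound on the measure of the supports in \eqref{pieces}, $\sum_{j<q}\norm{\td u_j}_\infty\le C'\mathsf y$. We have $D\td\varpi_j=-\td u\cdot\na\varpi_j^*$. By Lemma \ref{lem:quiet}, $\ell_j|\na\varpi_j^*|\le C'M_j$, and $\sum_{j<q}M_j\le2/\Lambda$. In the original variables $\sum_jM_j\ell_j\le1$, so the bound on $\td\sigma$ in the proof of Lemma \ref{lem:compr} contributes at most $\theta^{10}$ to $\mathsf y$. Therefore
\[
\mathsf y(s)\le\theta^{10}+\frac{C'}\Lambda\int_0^s(\mathsf y+Z+\theta^{10})\,ds',
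\]
where $Z$ is the supremum of $|\td u_q+\td u^{>q}|$ on $\bigcup_{j<q}\supp\omega_j^*$. Thus
\begin{equation}\label{ybd}
\mathsf y\lessapprox\theta^{10}+\sup Z .
\end{equation}

By Lemma \ref{lem:sep}, the supports just mentioned have distance at least $R\theta^{-1/b}/C$ from $x_q^*$. As long as $\mathsf y\le1$, we have $|\td u|\le C$. Apply \eqref{curve} for the reference solution. For both solutions, the vortex $q$ stays within $CL$ of $x_q^*$, and the smaller vortices stay within $CL$ of $x_{q+1}^*$. All of them have zero circulation, so $Z\lessapprox\theta^{2/b}$. By \eqref{ybd} and continuity, $\mathsf y\lessapprox\theta^{2/b}$ on $[0,S]$.

\emph{The smaller vortices.} For both solutions, the particles of the vortices $j>q$ have velocity $u^{*,<q+1}+O(\theta+\bar\fm)$. By \eqref{curve}, their distance from $x_{q+1}^*$ is $\lessapprox\theta+\bar\fm$. Also $\norm{\td\omega^{>q}}_1\le C\theta^2$ and $\int\td\omega^{>q}=0$. Hence, at distance $\rho\ge R/2$ from $x_{q+1}^*$,
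\[
|\td u^{>q}|\lessapprox\theta^2(\theta+\bar\fm)\rho^{-2}.
\]
Together with $\norm{\td\omega_q}_1\le C\bar\fm$, this gives $Z\lessapprox\theta^{2/b}\bar\fm$. So $\mathsf y\lessapprox\theta^{2/b}\bar\fm$, and (i) follows.

\emph{The multipole expansion.} Now let $\bar\fm\le C\theta^{5/2}$. Since $2/b>1.98$, we get $\mathsf y\le\theta^{4.4}$. Hence $|\td u^{<q+1}|\le C\theta^{5/2}$ and $\td e=\td u^{>q}+O(\theta^{4.4})$.

Let $z'$ be the complex coordinate centred at $x_{q+1}^*$. On the support of $\td\omega^{>q}$ we have $|z'|\lessapprox\theta$. The vortices $j>q+1$ have total $L^1$ norm at most $C\theta^4$. Therefore
\begin{equation}\label{mom}
\int z'^2\td\omega^{>q}=\Lambda\theta^4\td Q(\Lambda s)+O(\theta^5),\qquad
\int|z'|^2|\td\omega^{>q}|\le\Lambda\theta^4\cM(\Lambda s)+O(\theta^5).
\end{equation}

The dipole moment $\td I=\int z'\td\omega^{>q}$ vanishes at $s=0$, because the summands in \eqref{data} are divergence-free and compactly supported. Since $\cK$ is odd, $\int u^{>q}\omega^{>q}=0$ for both solutions. Identifying vectors with complex numbers, we get
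\[
\frac{d\td I}{ds}=\int\td u^{<q+1}\omega^{>q}+\int u^{*,<q+1}\td\omega^{>q}.
\]
The first integral is $O(\theta^{4.5})$. In the second, expand $u^{*,<q+1}$ at $x_{q+1}^*$. Its gradient there is $O(1/M_q)$, where $M_q$ has its original value. The fields $u_j^*$ with $j\le q$ have second derivatives of total size $O(R^{-3})$. The Taylor remainder of $u_\ext^*$ is $O(\theta^{10})$, by its $C^{1,1/2}$ bound in the original variables. By \eqref{mom} and Gr\"onwall's inequality,
\begin{equation}\label{dip}
|\td I(s)|\le C\theta^4R^{-3}\cM^\sharp(s)+C\theta^{4.4}.
\end{equation}

On $B_2$ we have $\td u^{>q}=\na^\perp H$, where $H$ is harmonic. By Lemma \ref{lem:sep}(c), $z'=R(1+o(1))$ there. The moments of order three and higher contribute $\lessapprox\theta^5$, so
\[
4\pi\,\pa_zH=\frac{\td I}{z'^2}+\frac{\Lambda\theta^4\td Q(\Lambda s)}{z'^3}+O(\theta^{4.4}).
\]
The remainder is holomorphic, so the expansion can be differentiated at $y=0$. With \eqref{dip} and Lemma \ref{lem:vortex}(iii), this gives \eqref{eta} and \eqref{signal}, where $c_1=-3c_0\Lambda/(4\pi)$.
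\end{proof}

\subsection{Growth of the unstable mode}
Suppose that $\supp\omega_q\subset\overline{B_2}$. Subtracting the two equations \eqref{local}, we find
\[
\pa_s\td v=\cL\td v-\PP(\Theta\td e^\perp)+E,\qquad
E=-\PP\big(\zeta_q^*(\td v+\td e)^\perp+\td\omega_q(v_q^*+e_q^*+\td v+\td e)^\perp\big).
\]
By Lemma \ref{lem:quiet} and \eqref{duh},
\begin{equation}\label{aeq}
\frac{d\td a}{ds}=\lambda\td a+a(-\PP(\Theta\td e^\perp))+a(E),\qquad \norm E_2\le C(M^{-4/5}+\fm)(\fm+\eta).
\end{equation}
The transport equation for $\td\varpi_q$ gives
\[
\fm(s)\le C\fm(0)+C\eta(s)+C\int_0^s(\norm{\td v}_\infty+\eta)\,ds' .
\]
By \eqref{interp}, $\norm{\td v}_\infty\le\epsilon\fm+C_\epsilon\norm{\td v}_2$ for every $\epsilon>0$. Insert \eqref{duh} and apply Gr\"onwall's inequality. With $\nu=10^{-4}$, we obtain
\begin{equation}\label{meq}
\fm(s)\le Ce^{\nu s}\fm(0)+C\eta(s)+C\int_0^se^{\nu(s-s')}\big(|\td a|+\eta+\norm E_2\big)\,ds' .
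\end{equation}
Note that $\td a(0)=0$ if $q<n$, and $\td a(0)=\theta$ if $q=n$. In both cases $\fm(0)\le C|\td a(0)|$.

\begin{lem}\label{lem:growth}
There is $C_1$ such that the following holds for every sufficiently small fixed $\delta>0$. Let $S\le L$, and suppose that $|\td a|\le\delta$ and $\eta\le\bar\eta\le\theta$ on $[0,S]$. Put $\eta'=\theta^{-1/20}\bar\eta$. Then on $[0,S]$ we have $\supp\omega_q\subset B_2$ and
\[
\fm\le C_1|\td a|+\eta',\qquad\text{and}\qquad \tfrac34|\td a|\le\tfrac d{ds}|\td a|\le2|\td a|\quad\text{whenever }|\td a|\ge\eta' .
\]
\end{lem}

\begin{proof}
Let $\mathcal A=|\td a|+C_2\bar\eta e^{2\nu s}$, and note that $e^{2\nu L}=\theta^{-1/50}$. Consider the maximal initial interval on which $\supp\omega_q\subset\overline{B_2}$ and $\fm\le C_1\mathcal A$.

By \eqref{aeq}, $\norm E_2\le(CC_1^2\delta+o(1))\mathcal A$ there. If $C_2$ is large and $C_1^2\delta$ is small, then
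\[
\Big|\frac{d\td a}{ds}-\lambda\td a\Big|\le\frac\nu2\mathcal A .
\]
It follows that $\mathcal A'\ge\frac32\nu\mathcal A$. Hence \eqref{meq} gives $\fm\le C\mathcal A$, with $C$ independent of $C_1$, and we take $C_1=2C$. This also gives the stated bound on $\fm$.

When $|\td a|\ge\eta'$ we have $\mathcal A\le2|\td a|$, and the bounds on $\frac d{ds}|\td a|$ follow. They imply
\begin{equation}\label{back}
|\td a(s')|\le e^{-3(s-s')/4}|\td a(s)|+\eta'\qquad(s'\le s).
\end{equation}
The radial velocity on $B_2$ is $O(M^{-4/5}+\fm+\bar\eta)$. By \eqref{back}, its time integral is at most $CC_1\delta+o(1)<\frac12$. So the maximal interval is all of $[0,S]$.
\end{proof}

\section{Proof of the key inductive proposition}

\begin{prop}[Inductive proposition]\label{p:ind}
Fix a small $\delta>0$ and let $q_0$ be large. For each $q=n,n-1,\dots,q_0$ there is a time $s_q$, in $q$-units, with
\[
\tfrac12\log(\delta/\theta_q)\le s_q\le L_q,\qquad |\td a(s_q)|=\delta,
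\]
such that on $[0,s_q]$
\begin{equation}\label{ind}
\supp\omega_q\subset B_2,\qquad \fm(s)\le C_1\delta e^{3(s-s_q)/4}+\theta_q,\qquad \norm{\na\omega_q}_\infty\le C .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a small amplitude suffices.} By Lemma \ref{lem:env}(i), $\eta\le\theta^{1.9}$ on $[0,L]$. So Lemma \ref{lem:growth} applies with $\eta'=\theta^{1.85}$ until $|\td a|$ reaches $\delta$. In particular, $\fm\le C\theta^{3/2}$ on any initial interval on which $|\td a|\le\theta^{3/2}$. On such an interval Lemma \ref{lem:env}(i) improves to $\eta\le\theta^{2.9}$, and Lemma \ref{lem:growth} applies with $\eta'=\theta^{2.85}$.

Suppose that $|\td a|\ge\theta^{5/2}$ at some time $s\le L/2$. By the two applications of Lemma \ref{lem:growth}, $|\td a|$ then grows at rate at least $3/4$. It reaches $\delta$ at a first time
\[
s_q\le\frac L2+\frac43\cdot\frac52\cdot\frac L{100}\le L .
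\]
The lower bound on $s_q$ follows from $|\td a(0)|\le\theta$ and the upper bound on the growth rate. The first two assertions in \eqref{ind} follow from Lemma \ref{lem:growth} and \eqref{back}.

For the third, apply \eqref{ej} to the unstarred solution. Its own centre is within $CL$ of $B_2$, by Lemma \ref{lem:sep}(b). Together with the bound on $\eta$, this gives $\norm{e_q}_{C^1(B_2)}\le C/M$. Also $\norm{\zeta_q}_\infty\le\fm+M^{-4/5}$. The left-hand side of the smallness condition in Lemma \ref{lem:grad} is thus at most $C\sqrt{C_1\delta}+o(1)$, and that lemma applies when $\delta$ is small.

Since $\td a(0)=\theta$ for $q=n$, this proves the case $q=n$.

\emph{Step 2: the inductive step.} Let $q<n$, and assume the proposition for $q+1$. By Step 1, it suffices to exclude that
\begin{equation}\label{contra}
|\td a|<\theta^{5/2}\quad\text{on }[0,L/2].
\end{equation}
Suppose that this happens along a sequence of triples $(q_0,q,n)$ with $q_0\to\infty$. By Step 1, $\fm\le C\theta^{5/2}$ on $[0,L/2]$, so Lemma \ref{lem:env}(ii) applies.

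We first describe the vortex $q+1$, in $(q+1)$-units, on $[0,\Lambda L/2]$. Write $\bar s=s_{q+1}\le bL$. By Lemmas \ref{lem:sep}(a) and \ref{lem:env}(ii) and by \eqref{pieces}, on its support
\begin{equation}\label{eq1}
|e_{q+1}(s,y)|\le C|y|/M+C\theta .
\end{equation}
So after time $\bar s$ its support has radius at most $C(1+s-\bar s)$. The same holds for $\omega_{q+1}^*$: use Lemma \ref{lem:quiet} for $s\le2L_{q+1}$, and Lemma \ref{lem:sep}(b) for $s\ge2L_{q+1}\ge2\bar s$. With \eqref{ind}, we obtain
\begin{equation}\label{Mbd}
|\td Q(s)|\le\cM(s)\le
\begin{cases}
Ce^{3(s-\bar s)/4}+C\theta,&s\le\bar s,\\
C(1+s-\bar s)^2,&s\ge\bar s .
\end{cases}
\end{equation}

Return to $q$-units. Put $\norm{g}_*=\int_0^{L/2}e^{-s}|g(s)|\,ds$ and $\kappa=\theta^4R^{-4}e^{-\bar s/\Lambda}$. Since $e^{\bar s/\Lambda}\lessapprox1$, we have $\theta^{4.4}=o(\kappa)$. By \eqref{Mbd} and \eqref{eta},
\[
\norm{\cM^\sharp}_*\le Ce^{-\bar s/\Lambda},\qquad \norm\eta_*\le CR\kappa .
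\]
Write $\mathsf E(s)=\norm{E(s)}_2$. Since $\td a(0)=\fm(0)=0$, \eqref{aeq} and \eqref{meq} give
\begin{gather*}
\norm{\td a}_*\le CL(\norm\eta_*+\norm{\mathsf E}_*),\qquad \norm\fm_*\le C(\norm{\td a}_*+\norm\eta_*+\norm{\mathsf E}_*),\\
\norm{\mathsf E}_*\le CM^{-4/5}(\norm\fm_*+\norm\eta_*).
\end{gather*}
As $R=M^{2/3}$ and $K\ge100$, it follows that $\norm{\mathsf E}_*\le CM^{-4/5}LR\kappa=o(\kappa)$.

Multiply \eqref{aeq} by $e^{-\lambda s}$ and integrate over $[0,L/2]$. By \eqref{contra}, the boundary term is at most $e^{-L/2}=\theta^{50}$. Using \eqref{signal}, we find
\[
\int_0^{L/2}e^{-\lambda s}\td Q(\Lambda s)\,ds=o(e^{-\bar s/\Lambda}).
\]
After the substitution $\Lambda s=\bar s+\tau$, this reads
\begin{equation}\label{zero}
\int_{-\bar s}^{\Lambda L/2-\bar s}e^{-\lambda\tau/\Lambda}\td Q(\bar s+\tau)\,d\tau\longrightarrow0 .
\end{equation}

The limits of integration tend to $-\infty$ and $+\infty$. In $(q+1)$-units, the functions $\omega_{q+1}(\bar s+\tau)$ are uniformly bounded, and their supports are locally bounded in $\tau$. By \eqref{local}, they are weakly equicontinuous in $\tau$. A subsequence converges weakly-$*$ for every $\tau$, and the corresponding velocities converge locally uniformly and in $L^2$. By \eqref{eq1}, the limit $\omega=\Theta+\zeta$ solves the incompressible Euler equations.

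By Lemma \ref{lem:quiet}, $\omega_{q+1}^*(\bar s+\tau)\to\Theta$ for every $\tau$. Hence $|a(\cK*\zeta(0))|=\delta$, and by \eqref{ind} the limit is an unstable orbit. Moreover, $\td Q(\bar s+\tau)$ tends to its quadrupole moment $Q(\tau)$.

The term $C\theta$ in \eqref{Mbd} contributes $O(\theta e^{\bar s/\Lambda})=o(1)$ to \eqref{zero}. For the rest we use dominated convergence, and obtain $\int_\R e^{-\lambda\tau/\Lambda}Q(\tau)\,d\tau=0$. This contradicts \eqref{laplace}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:bif}]
Take $q=q_0$ and $s=s_{q_0}$. Then $\norm{\td v}_2\ge\delta/C$. Outside $B_2$, the field $\td v$ is divergence-free, curl-free and $O(|y|^{-2})$. The maximum principle therefore gives $\norm{\td v}_2\le C\norm{\td v}_{L^\infty(B_2)}$. On $B_2$ we have $\td u=\td v+\td e$ and $|\td e|\le\theta_{q_0}$. In the original variables, it follows that
\[
\norm{u[\ba]-u[\ba^*]}_{C^0([0,T]\times\T^2)}\ge C^{-1}\delta M_{q_0}\ell_{q_0}=:\kappa_0 .
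\]
This bound does not depend on $n$.
\end{proof}

\appendix
\section{A technical lemma}

The following consequence of the commutator estimate of Constantin, E and Titi \cite{CET} is not used in the proofs above. It applies to two solutions with a common smooth density, and to any two solutions when $p$ is constant.

\begin{lem}\label{lem:rigid}
Let $\beta>1/3$, and let $G$ be a smooth vector field on $[0,T]\times\T^d$. For given initial data, \eqref{CE} has at most one solution in $C^\beta$ with $\varrho>0$ and $\na p(\varrho)=-\varrho G$.
\end{lem}

\begin{proof}
Let $\Phi_t$ be the flow of $x'=v$, $v'=G(t,x)$. For $\chi\in C_c^\infty(\T^d\times\R^d)$, set $\Psi=\chi\circ\Phi_t^{-1}$. Mollify in space at scale $\epsilon$, and put
\[
u^\epsilon=m_\epsilon/\varrho_\epsilon,\qquad S_\epsilon=(\varrho u\otimes u)_\epsilon-\varrho_\epsilon u^\epsilon\otimes u^\epsilon .
\]
Then $S_\epsilon=O(\epsilon^{2\beta})$ and $\na u^\epsilon=O(\epsilon^{\beta-1})$. Moreover, $\pa_t\varrho_\epsilon+\div(\varrho_\epsilon u^\epsilon)=0$ and
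\[
\varrho_\epsilon(\pa_t+u^\epsilon\cdot\na)u^\epsilon=\varrho_\epsilon G-\div S_\epsilon+O(\epsilon).
\]
Since $\pa_t\Psi+v\cdot\na_x\Psi+G\cdot\na_v\Psi=0$, an integration by parts gives
\[
\frac d{dt}\int\varrho_\epsilon\Psi(t,x,u^\epsilon)\,dx=O(\epsilon+\epsilon^{3\beta-1}).
\]
Thus the measure $\varrho(t,x)\,dx\otimes\delta_{u(t,x)}$ is the image of its initial value under $\Phi_t$. This determines $\varrho$ and $u$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} D.~W. Boutros and S.~Markfelder. Non-uniqueness of global-in-time admissible weak solutions to the isentropic compressible Euler equations for a dense set of initial data. arXiv:2606.14308, 2026.

\bibitem{CFMS} \'A.~Castro, D.~Faraco, F.~Mengual, and M.~Solera. A proof of Vishik's nonuniqueness theorem for the forced 2D Euler equation. arXiv:2404.15995, 2024.

\bibitem{Ch} E.~Chiodaroli. A counterexample to well-posedness of entropy solutions to the compressible Euler system. \emph{J. Hyperbolic Differ. Equ.}, 11:493--519, 2014.

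\bibitem{CDK} E.~Chiodaroli, C.~De~Lellis, and O.~Kreml. Global ill-posedness of the isentropic system of gas dynamics. \emph{Comm. Pure Appl. Math.}, 68:1157--1190, 2015.

\bibitem{Choi} H.~Choi. Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity. arXiv:2610.37653, 2026.

\bibitem{Co} M.~P. Coiculescu. Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II. arXiv:2610.30655 and arXiv:2611.10211, 2026.

\bibitem{CL} F.~Colombini and N.~Lerner. Hyperbolic operators with non-Lipschitz coefficients. \emph{Duke Math. J.}, 77:657--698, 1995.

\bibitem{CET} P.~Constantin, W.~E, and E.~Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.}, 165:207--209, 1994.

\bibitem{Daf} C.~M. Dafermos. \emph{Hyperbolic Conservation Laws in Continuum Physics}. Springer, 3rd edition, 2010.

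\bibitem{DLS} C.~De~Lellis and L.~Sz\'ekelyhidi, Jr. On admissibility criteria for weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.}, 195:225--260, 2010.

\bibitem{FGSW} E.~Feireisl, P.~Gwiazda, A.~\'Swierczewska-Gwiazda, and E.~Wiedemann. Regularity and energy conservation for the compressible Euler equations. \emph{Arch. Ration. Mech. Anal.}, 223:1375--1395, 2017.

\bibitem{GK} V.~Giri and H.~Kwon. On non-uniqueness of continuous entropy solutions to the isentropic compressible Euler equations. arXiv:2109.12165, 2021.

\bibitem{HQSZ1} T.~Y. Hou, X.~Qin, P.~Song, and W.~Zhang. A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations. arXiv:2610.40552, 2026.

\bibitem{HQSZ2} T.~Y. Hou, X.~Qin, P.~Song, and W.~Zhang. Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity. arXiv:2610.40553, 2026.

\bibitem{Ma} A.~Majda. \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}. Springer, 1984.

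\bibitem{MQ} S.~Mao and P.~Qu. An Onsager-type theorem for the compressible Euler equations. arXiv:2610.41499, 2026.

\bibitem{Sh} J.~Shatah. Normal forms and quadratic nonlinear Klein--Gordon equations. \emph{Comm. Pure Appl. Math.}, 38:685--696, 1985.

\bibitem{Vi} M.~Vishik. Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid. Part I. arXiv:1805.09426, 2018.

\bibitem{Yu} V.~I. Yudovich. Non-stationary flows of an ideal incompressible fluid. \emph{Zh. Vychisl. Mat. i Mat. Fiz.}, 3:1032--1066, 1963.

\bibitem{Zh} H.~Zhang. Low regularity solutions of two-dimensional compressible Euler equations with dynamic vorticity. arXiv:2012.01060, 2020.

\end{thebibliography}

\end{document}
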